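\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\arabic*),leftmargin=*}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Zx}{\widehat{\mathbb{Z}}^{\times}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Dehn filling and profinite rigidity from boundary cohomology]{Dehn filling and profinite rigidity of cusped hyperbolic 3-manifolds from boundary cohomology}
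\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
X.~Xu proved that a profinite isomorphism between cusped hyperbolic 3-manifolds matches up their Dehn fillings, and deduced that a list of such manifolds are profinitely rigid among compact orientable 3-manifolds. We give a one-page proof of the first theorem. Its main step is the vanishing of a cup product on the boundary of a finite cover, which takes the place of Liu's regularity theorem. The same vanishing with twisted coefficients leads to a short proof of the second theorem, valid for every cusped hyperbolic 3-manifold. Neither proof uses fibrations, the Thurston norm or exceptional fillings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The finite quotients of a group $G$ form an inverse system, whose limit $\widehat G$ is the \emph{profinite completion} of $G$. For a 3-manifold group, the completion records all the finite covers of the manifold, and one would like to recover the manifold from it.

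\begin{definition}
A member $M$ of a class of compact 3-manifolds is \emph{profinitely rigid} in that class if every member $N$ with $\widehat{\pi_1N}\cong\widehat{\pi_1M}$ is homeomorphic to $M$.
\end{definition}

\begin{convention}
Our 3-manifolds are connected and have no spheres in their boundary. A \emph{cusped hyperbolic 3-manifold} is a compact orientable 3-manifold with non-empty toral boundary whose interior has a complete hyperbolic metric of finite volume.
\end{convention}

Wilton--Zalesskii \cite{WZ17,WZ17b,WZ19} showed that the completion recognises hyperbolic manifolds and their cusps. Bridson--Reid \cite{BR20} proved that the figure-eight knot complement is profinitely rigid among 3-manifolds, and Liu \cite{Liu23} proved that only finitely many finite-volume hyperbolic 3-manifolds share a given completion.

\subsection{Matching up Dehn fillings}
Choose a slope $c_i$, possibly empty, on each boundary torus of $M$, and write $M_{(c_i)}$ for the Dehn filling along the non-empty ones. The following is \cite[Theorem A]{Xu24b}.

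\begin{mainthm}[Xu]\label{A}
Let $M$ and $N$ be cusped hyperbolic 3-manifolds, and let $f:\widehat{\pi_1M}\to\widehat{\pi_1N}$ be an isomorphism. There is a homeomorphism $\Psi:\partial M\to\partial N$ such that, for every choice $(c_i)$ of possibly empty slopes, $f$ descends to an isomorphism
\[
\widehat{\pi_1M_{(c_i)}}\cong\widehat{\pi_1N_{(\Psi(c_i))}}
\]
which respects the peripheral structure.
\end{mainthm}

The substance of the theorem is \emph{peripheral $\Zx$-regularity}: on each cusp, $f$ is an integer matrix times a unit of $\Zh$. In \cite{Xu24b} this is quoted from \cite[Theorem 7.2]{Xu24a}. The proof there rests on Liu's $\Zx$-regularity theorem \cite{Liu23}, which depends on virtual fibering and on an analysis of the fibered cones of the Thurston norm. The sharper regularity theorems of Xu \cite{Xu25} and Hanany \cite{Han26} also build on Liu's theorem.

We prove peripheral $\Zx$-regularity directly. Given a slope, we take an integral class on a finite cover of $M$ whose restriction to the boundary sees only that slope. Its boundary values define a system of linear equations with integer coefficients on the corresponding cover of $N$. Because cup products vanish on the boundary, all solutions of this system determine one and the same rational slope of $N$. Three slopes then determine the matrix. The outside inputs are the recognition of cusps by Wilton--Zalesskii and the virtual specialness of long group-theoretic Dehn fillings. Detecting slopes by the homology of finite covers is an older idea; see Cooper--Walsh \cite{CW06}.

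\subsection{Profinite rigidity}
In \cite[Theorem B]{Xu24b}, Theorem~\ref{A} is combined with classification theorems for exceptional fillings to prove rigidity for a list of twelve cusped hyperbolic manifolds or families. The list includes the Whitehead link complement, the hyperbolic twist knot complements and the Berge manifold. We treat the whole list at once.

\begin{mainthm}\label{B}
Every cusped hyperbolic 3-manifold is profinitely rigid among compact orientable 3-manifolds.
\end{mainthm}

This statement is not new. Xu \cite{Xu26} has recently proved that all lattices in $\PSL_2(\CC)$ are profinitely rigid among themselves; see also Hou \cite{Hou26}. Those papers include closed manifolds, which our method does not reach. We use nothing from them.

For Theorem~\ref{B}, we pass to the quotients in which the $n$-th powers of peripheral elements are killed. Eisenstein series give explicit twisted classes on $N$ whose boundary values link any two cusps of the corresponding infinite cover. By L\"uck approximation, these boundary values are also visible from $M$. This forces the two discrete quotients to coincide inside their common completion, and a theorem of Dahmani--Guirardel \cite{DG18} then recovers the groups.

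Several ingredients of this argument are borrowed. Constructing cohomology classes by Eisenstein series is due to Harder \cite{Har75}. Moving a representation through a profinite isomorphism by way of a $p$-adic field is the method of Bridson--McReynolds--Reid--Spitler \cite{BMRS20}. Menal-Ferrer--Porti \cite{MFP14} described the cohomology of a cusp with coefficients in symmetric powers, and let the power vary in order to recover complex lengths.

\subsection*{Structure of the paper}
Section~\ref{S2} states the results that we quote and fixes notation. Theorem~\ref{A} is proved in Section~\ref{S3}, from Propositions~\ref{WZ}(1) and~\ref{fill} alone. Theorem~\ref{B} is proved in Sections~\ref{S4} and~\ref{S5}, which do not depend on Section~\ref{S3}.

\section{Preliminaries}\label{S2}

Homomorphisms between profinite groups are continuous, and an overline denotes closure. The completion of $G/\ncl{S}$ is $\widehat G/\overline{\ncl{S}}$, and the completion of a finite-index subgroup of $G$ is its closure in $\widehat G$. The ring $\Zh$ is torsion-free, hence flat over $\Z$, and $\Z\cap\Zx=\{\pm1\}$. For an abelian group $P$, we write $P^n$ for the subgroup of $n$-th powers.

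\subsection{Cusps in the profinite completion}

\begin{definition}
An isomorphism $\widehat{\pi_1M}\to\widehat{\pi_1N}$ \emph{respects the peripheral structure} if the boundary components can be paired off so that the closure of the image of each $\pi_1\partial_iM$ is sent to a conjugate of the closure of the image of $\pi_1\partial_iN$.
\end{definition}

\begin{proposition}\label{WZ}
Let $M$ be a cusped hyperbolic 3-manifold with peripheral subgroups $P_1,\dots,P_s$.
\begin{enumerate}
\item \textup{(\cite{Ham01}, \cite[Proposition 3.1]{WZ19})} We have $\overline{P_i}=\widehat{P_i}\cong\Zh^2$. A closed subgroup of $\widehat{\pi_1M}$ isomorphic to $\Zh^2$ is conjugate into $\overline{P_i}$ for exactly one $i$.
\item \textup{(\cite{WZ17,WZ17b}, see \cite[Theorems 4.18 and 4.20]{Rei18})} A compact orientable 3-manifold $N$ with $\widehat{\pi_1N}\cong\widehat{\pi_1M}$ is cusped hyperbolic.
\end{enumerate}
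\end{proposition}

\begin{convention}\label{setup}
Given cusped hyperbolic $M,N$ and an isomorphism $f$ of their completions, we use $f$ to view $\Gamma=\pi_1M$ and $\Delta=\pi_1N$ as dense subgroups of one group $\Pi=\widehat\Gamma=\widehat\Delta$. Let $P_i\le\Gamma$ and $Q_j\le\Delta$ be the peripheral subgroups. A closed subgroup of $\Pi$ is never conjugate to a proper subgroup of itself, as one sees in finite quotients. So Proposition~\ref{WZ}(1), applied in both directions, gives a numbering of the cusps and elements $g_i\in\Pi$ with
\[
g_i\overline{P_i}g_i^{-1}=\overline{Q_i}=:T_i\qquad(1\le i\le s).
\]
Composing $f$ with an inner automorphism affects none of our statements, so we assume $g_1=1$.
\end{convention}

\subsection{Group-theoretic Dehn fillings}

\begin{proposition}\label{fill}
Let $\Gamma$ be the group of a cusped hyperbolic 3-manifold, with peripheral subgroups $P_i$. There is an $m\ge1$ such that, for all non-trivial subgroups $K_i\le P_i^m$, the group $G=\Gamma/\ncl{K_1,\dots,K_s}$ has the following properties.
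\begin{enumerate}
\item $G$ is residually finite, and each $P_i/K_i$ embeds in $G$.
\item For each $t\in G$ of infinite order, some finite-index normal subgroup of $G$ has a homomorphism to $\Z$ which is non-zero on a power of $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\Gamma$ is hyperbolic relative to the $P_i$, so the $P_i/K_i$ embed once the $K_i$ avoid a fixed finite set of non-trivial elements \cite[Theorem 1.1]{Osi07}. It is also virtually compact special \cite{Wis21}, \cite[Theorem A]{GM21}. For such groups, the relatively hyperbolic form of Wise's malnormal special quotient theorem \cite{Ein25} gives finite-index subgroups $\dot P_i\le P_i$ such that $G$ is virtually special whenever $K_i\le\dot P_i$ and each $P_i/K_i$ is hyperbolic and virtually special. Our $P_i/K_i$ are virtually cyclic, so this applies for a suitable $m$.

Thus $G$ virtually embeds in a right-angled Artin group \cite{HW08}, and is virtually RFRS \cite[Corollary 2.3]{Ago08}. In particular it has a chain $G_0\ge G_1\ge\cdots$ of finite-index subgroups, with trivial intersection, such that the elements of $G_l\setminus G_{l+1}$ are non-zero in $H_1(G_l;\Q)$. For (2), apply this to a non-trivial power of $t$ in $G_0$, and restrict to the normal core of $G_l$.
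\end{proof}

The next two results are needed only for Theorem~\ref{B}.

\begin{proposition}[Dahmani--Guirardel {\cite[Theorem 3]{DG18}}]\label{DG}
Let $\Gamma,\Delta$ be groups of cusped hyperbolic 3-manifolds, with peripheral subgroups $P_1,\dots,P_s$ and $Q_1,\dots,Q_s$. Suppose that for infinitely many $n$ there is an isomorphism
\[
\Gamma/\ncl{P_1^n,\dots,P_s^n}\cong\Delta/\ncl{Q_1^n,\dots,Q_s^n}
\]
taking the image of each $P_i$ to a conjugate of the image of $Q_i$. Then $\Gamma\cong\Delta$.
\end{proposition}

Their theorem concerns any cofinal sequences of fillings of non-elementary relatively hyperbolic groups which have infinite peripheral subgroups and do not split, relative to these, over a finite, virtually cyclic or parabolic subgroup. In our case such a splitting would give an essential sphere, disc, annulus or torus \cite[Proposition 2.3.1]{CS83}, and there is none.

\subsection{L\"uck approximation}
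Let $\dim_\Lambda$ be the von Neumann dimension of closed subspaces of $\ell^2(\Lambda)^r$ that are invariant under right translation by the group $\Lambda$. It is strictly monotone, and a bounded equivariant operator $D$ on such a subspace $U$ satisfies $\dim_\Lambda U=\dim_\Lambda\ker D+\dim_\Lambda\overline{D(U)}$; see \cite[Theorem 1.12]{Luc02}. L\"uck proved the following for rational coefficients, and Jaikin-Zapirain for complex ones.

\begin{proposition}[{\cite[Theorem 1.3]{JZ19}}]\label{Luck}
Let $\Lambda$ be finitely generated, and let $\Lambda_1\ge\Lambda_2\ge\cdots$ be finite-index normal subgroups with trivial intersection. For every matrix $D$ over $\CC\Lambda$ with $r$ columns,
\[
\lim_{l\to\infty}\frac{\dim_\CC\ker\bigl(D\mid\CC[\Lambda/\Lambda_l]^r\bigr)}{[\Lambda:\Lambda_l]}=\dim_\Lambda\ker\bigl(D\mid\ell^2(\Lambda)^r\bigr).
\]
\end{proposition}

\section{Peripheral regularity and Dehn fillings}\label{S3}

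\subsection{Rationality of slopes}
We follow Convention~\ref{setup}. The free $\Zh$-module $\Hom(T_1,\Zh)$ contains $\Hom(P_1,\Z)$ and $\Hom(Q_1,\Z)$, and a $\Z$-basis of either one is a $\Zh$-basis.

\begin{lemma}\label{slope}
Every primitive $\xi\in\Hom(P_1,\Z)$ equals $\lambda\eta$ for some $\lambda\in\Zx$ and $\eta\in\Hom(Q_1,\Z)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a class on a cover of $M$.}
Let $c$ generate $\ker\xi\le P_1$. Apply Proposition~\ref{fill} with $K_1=\langle c^m\rangle$ and $K_i=P_i^m$ for $i\ne1$. In the filling $G$, the image of $P_1$ is infinite, while $\langle c\rangle$ and the other $P_i$ have finite images. We obtain a finite-index normal subgroup $\Gamma'\le\Gamma$ and a homomorphism $\varphi:\Gamma'\to\Z$ which factors through the image of $\Gamma'$ in $G$ and is non-zero on $P_1\cap\Gamma'$.

Put $\Pi'=\overline{\Gamma'}$, $\Delta'=\Delta\cap\Pi'$, $F=\Pi/\Pi'$ and $d=|F|$. Homomorphisms from $\Gamma'$ or $\Delta'$ to $\Zh$ extend uniquely to $\Pi'$. For $\theta:\Pi'\to\Zh$ and $g\in F$, define a homomorphism
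\[
\theta_{i,g}:T_i\to\Zh,\qquad v\mapsto\theta(\tilde g\,v^d\,\tilde g^{-1}).
\]
It does not depend on the lift $\tilde g\in\Pi$ of $g$. To compute $\varphi_{i,g}$, choose $\tilde g\in\Gamma g_i^{-1}$ and evaluate on the dense subgroup $g_iP_ig_i^{-1}$. Since $\varphi$ kills every element of $\Gamma'$ whose image in $G$ has finite order, there are \emph{integers} $x_g$, not all zero, with
\begin{equation}\label{phi}
\varphi_{1,g}=x_g\,\xi,\qquad \varphi_{i,g}=0\quad(i\neq1),\qquad\text{for all }g\in F.
\end{equation}

\emph{Step 2: a linear system on the cover of $N$.}
For $R=\Z$ or $\Zh$, let $X(R)$ be the group of pairs $(\theta,\eta)\in\Hom(\Delta',R)\times\Hom(Q_1,R)$ with
\[
\theta_{1,g}=x_g\,\eta,\qquad \theta_{i,g}=0\quad(i\neq1),\qquad\text{for all }g\in F.
\]
This time choose $\tilde g\in\Delta$ and evaluate on generators of $Q_i$. Together with the relators of $\Delta'$, the conditions become finitely many homogeneous linear equations, with integer coefficients, in the values of $\theta$ and $\eta$ on generators. By flatness, $X(\Z)$ spans $X(\Zh)$ over $\Zh$. By \eqref{phi}, $(\varphi,\xi)\in X(\Zh)$. Hence $\xi$ lies in the $\Zh$-span of the group
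\[
Y=\{\eta\mid(\theta,\eta)\in X(\Z)\text{ for some }\theta\}\le\Hom(Q_1,\Z).
\]

\emph{Step 3: $Y$ is cyclic.}
Let $N'\to N$ be the cover with group $\Delta'$, and let $(\theta,\eta),(\theta',\eta')\in X(\Z)$. The classes $\theta,\theta'\in H^1(N';\Q)$ vanish on the boundary tori over $\partial_iN$ for $i\ne1$. Each $g\in F$ determines a torus over $\partial_1N$, on which they are the pull-backs of $x_g\eta/d$ and $x_g\eta'/d$. The number of $g$ which determine a given torus is its degree over $\partial_1N$. Since $\partial N'$ is null-homologous in $N'$,
\[
0=(\theta\smile\theta')[\partial N']=\frac1{d^2}\Bigl(\sum_{g\in F}x_g^2\Bigr)\,(\eta\smile\eta')[\partial_1N].
\]
The sum of squares is positive, so $\eta$ and $\eta'$ are linearly dependent. Thus $Y=\Z\eta$ for some $\eta$, and $\xi=\lambda\eta$ with $\lambda\in\Zh$. As $\xi$ takes the value $1$, the scalar $\lambda$ is a unit.
\end{proof}

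\begin{theorem}[Peripheral $\Zx$-regularity]\label{regular}
For each $i$ there are a unit $\lambda_i\in\Zx$ and an isomorphism $\psi_i:P_i\to Q_i$ such that $g_ivg_i^{-1}=\psi_i(v)^{\lambda_i}$ for all $v\in P_i$.
\end{theorem}

\begin{proof}
After conjugating $\Gamma$ by $g_i$ and renumbering, we may assume $i=1$. Let $\xi,\xi'$ be a basis of $\Hom(P_1,\Z)$. By Lemma~\ref{slope},
\[
\xi=\lambda\eta,\qquad\xi'=\lambda'\eta',\qquad\xi+\xi'=\mu\eta''
\]
with $\lambda,\lambda',\mu\in\Zx$ and $\eta,\eta',\eta''\in\Hom(Q_1,\Z)$. The determinant of $(\eta,\eta')$ in a basis of $\Hom(Q_1,\Z)$ lies in $\Z\cap\Zx$, so $\eta,\eta'$ is itself a basis. Write $\eta''=a\eta+b\eta'$. Then $\lambda=a\mu$ and $\lambda'=b\mu$, so $a,b\in\Z\cap\Zx=\{\pm1\}$. Changing the signs of $\eta,\eta'$, we get $\xi=\mu\eta$ and $\xi'=\mu\eta'$. Let $\psi_1$ send the basis dual to $\xi,\xi'$ to the basis dual to $\eta,\eta'$, and put $\lambda_1=\mu^{-1}$.
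\end{proof}

\subsection{Descending to the fillings}
The remaining step is formal, and is the same as in \cite{Xu24b}.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\Psi$ restrict on $\partial_iM$ to a homeomorphism onto $\partial_iN$ inducing $\psi_i$. Let $\gamma_i\in P_i$ represent $c_i$, with $\gamma_i=1$ for an empty slope. By Theorem~\ref{regular}, $\overline{\langle\gamma_i\rangle}$ is conjugate in $\Pi$ to $\overline{\langle\psi_i(\gamma_i)^{\lambda_i}\rangle}=\overline{\langle\psi_i(\gamma_i)\rangle}$. With van Kampen's theorem this gives
\[
\widehat{\pi_1M_{(c_i)}}=\Pi\big/\overline{\ncl{\gamma_1,\dots,\gamma_s}}=\Pi\big/\overline{\ncl{\psi_1(\gamma_1),\dots,\psi_s(\gamma_s)}}=\widehat{\pi_1N_{(\Psi(c_i))}}.
\]
At an unfilled torus, the two peripheral closures are the images of $\overline{P_i}$ and $\overline{Q_i}$. They are conjugate by the image of $g_i$.
\end{proof}

\section{Profinite detection of twisted boundary classes}\label{S4}

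We keep Convention~\ref{setup}, and fix $n\ge1$. Let
\[
\Pi_n=\Pi\big/\overline{\ncl{T_1^n,\dots,T_s^n}},
\]
and let $G$, $H$ and $A_i$ be the images of $\Gamma$, $\Delta$ and $T_i$ in $\Pi_n$. We keep the names of elements of $\Pi$ for their images. The finite group $A_i$ is the image of both $Q_i$ and $P_i':=g_iP_ig_i^{-1}$, so $A_i\le H\cap g_iGg_i^{-1}$. Let $\Lambda\le\Pi_n$ be the abstract group generated by $G$, $H$ and the $g_i$, and let $\eps_i\in\CC\Lambda$ be the average of the elements of $A_i$.

Our aim is to show that $G=H$. In this section we compare the boundary classes that come from $\Gamma$ with those that come from $\Delta$.

\subsection{The coefficients}
Embed $\Delta$ in $\PSL_2(\CC)$ by the holonomy of $N$. For an even integer $k\ge4$, it acts on $V=\mathrm{Sym}^k\CC^2$ and preserves the non-degenerate symmetric bilinear form given by $(a^k,b^k)=\det(a,b)^k$.

We extend this action to $\Pi$. By Cassels' theorem \cite{Cas76}, a finitely generated subring of $\CC$ embeds in $\Z_p$ for some prime $p$. Apply this to the ring generated by the matrix entries of $\Delta$. The inclusion of that ring in $\CC$ extends to a ring embedding $\Z_p\subset\CC$, because $\CC$ is algebraically closed and has transcendence degree $2^{\aleph_0}$ over the ring. Now $\Delta$ preserves $V_0=\mathrm{Sym}^k\Z_p^2$, whose automorphism group is profinite. So $\Pi$ acts continuously on $V_0$, and hence acts on $V=\CC\otimes_{\Z_p}V_0$. We shall need no information about the resulting action of $\Gamma$.

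Let $X$ be a finitely presented group, and let $\widehat X$ act continuously on a finitely generated free $\Z_p$-module $W$. A cocycle $X\to W$ extends uniquely to a continuous cocycle on $\widehat X$, since it defines a homomorphism to the profinite group $W\rtimes\widehat X$. As $\CC$ is flat over $\Z_p$,
\begin{equation}\label{compare}
Z^1(X;\CC\otimes_{\Z_p}W)=\CC\otimes_{\Z_p}Z^1_{\mathrm{cts}}(\widehat X;W),
\end{equation}
and likewise for $H^1$. Both $P_i'$ and $Q_i$ have completion $T_i$, so this identifies $H^1(P_i';V)$ with $H^1(Q_i;V)$.

\subsection{The space of boundary classes}
For a left $\CC\Lambda$-module $E$, give $V\otimes E$ the diagonal action and put
\[
B(E)=\bigoplus_{i=1}^sH^1(Q_i;V)\otimes E.
\]
A cocycle $\sigma:\Delta\to V\otimes E$ has a \emph{boundary class} in $B(E)$. Its $i$-th component is the class of $(1\otimes\eps_i)\sigma|_{Q_i}$ in $H^1(Q_i;V\otimes\eps_iE)=H^1(Q_i;V)\otimes\eps_iE$. The boundary class of a cocycle $\sigma:\Gamma\to V\otimes E$ is defined in the same way from the cocycles
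\[
P_i'\to V\otimes\eps_iE,\qquad v\mapsto(1\otimes\eps_i)\,g_i\,\sigma(g_i^{-1}vg_i).
\]
Let $L_\Delta(E),L_\Gamma(E)\subseteq B(E)$ be the two spaces of boundary classes.

\begin{proposition}\label{same}
For $E=\ell^2(\Lambda)$, the spaces $L_\Gamma(E)$ and $L_\Delta(E)$ have the same closure $L$.
\end{proposition}

\begin{proof}
First let $F$ be a finite quotient of $\Pi_n$. By \eqref{compare}, the cocycles on $\Gamma$ and on $\Delta$ with values in $V\otimes\CC F$ are spanned by the restrictions of the continuous cocycles $\sigma:\Pi\to V_0\otimes\Z F$. The two restrictions of such a $\sigma$ have the same boundary class, because
\[
g_i\,\sigma(g_i^{-1}vg_i)=\sigma(v)+(v-1)\sigma(g_i).
\]
Hence $L_\Gamma(\CC F)=L_\Delta(\CC F)$.

Now record a cocycle by its values on finitely many generators, in a basis of $V$. The relators and the boundary class are then given by matrices $D$ and $D'$ over $\CC\Lambda$ which do not depend on $E$. So $L_\Gamma(E)$ and $L_\Delta(E)$ have the form $D'(\ker D)$. Using block matrices, so does their sum. The formula
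\[
\dim\overline{D'(\ker D)}=\dim\ker D-\dim\ker\begin{pmatrix}D\\D'\end{pmatrix}
\]
holds for $\dim_\CC$ when $E=\CC F$, and for $\dim_\Lambda$ when $E=\ell^2(\Lambda)$. Let $F$ run through a cofinal tower of finite quotients of $\Pi_n$. These are quotients of $\Lambda$ whose kernels intersect trivially. By Proposition~\ref{Luck}, the closures of $L_\Gamma$, $L_\Delta$ and $L_\Gamma+L_\Delta$ in $B(\ell^2(\Lambda))$ have equal dimensions. By strict monotonicity they coincide.
\end{proof}

From now on $E=\ell^2(\Lambda)$, with the bilinear form $(u,u')=\sum_{x\in\Lambda}u(x)u'(x)$. The cup product on $\partial_iN$ and the form on $V$ give an alternating form $\langle\cdot,\cdot\rangle$ on $H^1(Q_i;V)$. Tensoring these forms and summing over $i$, we get a continuous bilinear form $\Omega$ on $B(E)$.

Let $\chi_i:E\to E$ be multiplication by the indicator function of $g_iG$, and let $\chi=\bigoplus_i(1\otimes\chi_i)$ act on $B(E)$. The space $L$ inherits one property from $\Gamma$ and one from $\Delta$.

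\begin{lemma}\label{two}
We have $\chi(L)\subseteq L$ and $\Omega(L,L)=0$.
\end{lemma}

\begin{proof}
The operator $\chi_1$ commutes with left translation by $G$. So if $\sigma$ is a cocycle on $\Gamma$, then so is $(1\otimes\chi_1)\sigma$. Since $A_ig_iG=g_iG$, we have $\eps_ig_i\chi_1=\chi_i\eps_ig_i$. Therefore $\chi$ preserves $L_\Gamma(E)$, and hence its closure.

The module $(1-\eps_i)E$ is a finite sum of eigenspaces $E'$ for non-trivial characters of $A_i$. As $Q_i$ is unipotent on $V$, for each $E'$ some $q\in Q_i$ makes $q-1$ invertible on $V\otimes E'$. But $q-1$ acts as zero on the cohomology of the abelian group $Q_i$. So $H^1(Q_i;V\otimes E')=0$, and the boundary class of a cocycle on $\Delta$ is simply the class of its restriction to $\partial N$. On the boundary classes of $\sigma$ and $\sigma'$, the value of $\Omega$ is thus $(\sigma\smile\sigma')[\partial N]=0$. By continuity $\Omega$ vanishes on $L$.
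\end{proof}

\section{Profinite rigidity from Eisenstein series}\label{S5}

\subsection{Forms attached to a cusp}
Use upper half-space coordinates $(z,t)$ on $\mathbb H^3$. Let $e_1,e_2$ be the standard basis of $\CC^2$, so that $e_1$ represents $\infty$ and $ze_1+e_2$ represents $z$. The group $\SL_2(\CC)$ acts on $V$-valued forms by $g\cdot\omega=g\circ(g^{-1})^*\omega$. The closed forms
\[
\alpha=(ze_1+e_2)^k\,dz,\qquad\beta=e_1^k\,d\bar z
\]
are invariant under $-1$ and under the stabiliser of $e_1$. For a non-zero vector $a=ge_1$ we may therefore put $\alpha_a=g\cdot\alpha$ and $\beta_a=g\cdot\beta$. These depend only on $\pm a$.

\begin{lemma}\label{integral}
Let $a,b\in\CC^2$ be linearly independent, and let $\Sigma$ be an oriented horosphere centred at the point represented by $a$. Then, with a sign depending only on the orientation,
\[
\int_\Sigma\alpha_a\wedge\alpha_b=\pm\frac{2\pi\sqrt{-1}}{k+1}\det(a,b)^{-k-2},\qquad\int_\Sigma\beta_a\wedge\alpha_b=0.
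\]
\end{lemma}

\begin{proof}
By invariance we may take $a=e_1$ and $b=\tau e_2$, where $\tau=\det(a,b)$. Then $b=ge_1$ for $g=\left(\begin{smallmatrix}0&-1/\tau\\ \tau&0\end{smallmatrix}\right)$. The first coordinate of $g^{-1}(z,t)$ is $-\zeta/\tau^2$, where $\zeta=\bar z/(|z|^2+t^2)$. So $\alpha_b=-\tau^{-k-2}(e_1+\zeta e_2)^k\,d\zeta$. On $\Sigma$, where $t$ is constant,
\[
\alpha\wedge\alpha_b=-\tau^{-k-2}\frac{t^{2k+2}}{(|z|^2+t^2)^{k+2}}\,dz\wedge d\bar z,\qquad
\beta\wedge\alpha_b=-\tau^{-k-2}\zeta^{k+2}\,dz\wedge d\bar z.
\]
Both forms are absolutely integrable, and polar coordinates give the result.
\end{proof}

Choose a non-zero vector $a_i$ fixed by $Q_i$ up to sign, independently of $k$. An invariant closed form $\omega$ defines the cocycle $\delta\mapsto\int_o^{\delta o}\omega$, where $o$ is a base point. Let $\alpha_i,\beta_i\in H^1(Q_i;V)$ be the classes of $\alpha_{a_i},\beta_{a_i}$. Since $\alpha\wedge\beta=dz\wedge d\bar z$, we have $\langle\alpha_i,\beta_i\rangle\ne0$. Also $H^0(Q_i;V)=\CC a_i^k$, so Poincar\'e duality and the vanishing of the Euler characteristic give $\dim H^1(Q_i;V)=2$. Thus $\alpha_i,\beta_i$ is a basis.

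\subsection{Eisenstein classes}
Given $i$ and $j$, let $\sum'_\delta$ denote a sum over the double cosets $Q_i\delta Q_j$ in $\Delta$, omitting the trivial double coset when $i=j$.

\begin{lemma}\label{Eis}
There are constants $\kappa_i\ne0$ with the following property. For each $j$ and each $u\in\eps_jE$, the space $L$ contains the vector
\[
\mathcal E_j(u)=\alpha_j\otimes u+\sum_{i=1}^s\beta_i\otimes S_{ij}u,\qquad\text{where}\quad S_{ij}u=\kappa_i\sideset{}{'}\sum_\delta\det(a_i,\delta a_j)^{-k-2}\,\eps_i\delta u.
\]
Moreover, $\sum'_\delta|\det(a_i,\delta a_j)|^{-k-2}<\infty$.
\end{lemma}

\begin{proof}
An $\mathrm{SU}(2)$-invariant norm on $V$ gives norms $|\cdot|_x$, for $x\in\mathbb H^3$, with $|gv|_{gx}=|v|_x$. With these and the hyperbolic metric, the norm of $\alpha$ at $(z,t)$ is a constant times $t^{k/2+1}$. So $\sum_{\delta\in\Delta/Q_j}|\alpha_{\delta a_j}|$ is a multiple of the classical Eisenstein series of the $j$-th cusp, with exponent $k/2+1$. This exponent exceeds $2$, so the series converges locally uniformly \cite[Section 3.2]{EGM98}. Since $\|\delta u\|=\|u\|$, the series
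\[
\omega=\sum_{\delta\in\Delta/Q_j}\alpha_{\delta a_j}\otimes\delta u
\]
converges absolutely and locally uniformly to a $\Delta$-invariant form. Like each of its subseries, it is the differential of a $C^1$ function, and its periods may be computed term by term. We compute the boundary class of its cocycle.

Group the terms of $(1\otimes\eps_i)\omega$ by the orbits of $Q_i$ on $\Delta/Q_j$. The vector $\eps_i\delta u$ is constant on each orbit. If $i=j$, the trivial coset contributes $\alpha_j\otimes u$. For any other orbit, $b=\delta a_j$ is independent of $a_i$. The orbit is then free, and it contributes $[\omega_b]\otimes\eps_i\delta u$, where $\omega_b=\sum_{q\in Q_i}\alpha_{qb}$.

Unfolding the torus $\Sigma/Q_i$ shows that $\langle\alpha_i,[\omega_b]\rangle$ and $\langle\beta_i,[\omega_b]\rangle$ are the two integrals of Lemma~\ref{integral}. Hence
\[
[\omega_b]=\kappa_i\det(a_i,b)^{-k-2}\beta_i,
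\]
with $\kappa_i\ne0$ independent of $b$. This gives the formula for $\mathcal E_j(u)$. The last assertion holds because the periods of the forms $\omega_b$ are absolutely summable.
\end{proof}

\subsection{Identifying the discrete fillings}

\begin{theorem}\label{equal}
For every $n\ge1$, the images $G$ and $H$ of $\Gamma$ and $\Delta$ in $\Pi_n$ are equal, and they contain every $g_j$.
\end{theorem}

\begin{proof}
We show that $H\subseteq g_jG$ for every $j$. This gives $g_j\in G$ and $H\subseteq G$, and exchanging $M$ and $N$ gives $G\subseteq H$.

Suppose that $h\in H\setminus g_jG$. Let $u\in\eps_1E$ and $u'\in\eps_jE$ be the indicator functions of $A_1$ and $A_jh$. Then $\chi_1u=u$, and $\chi_ju'=0$ because $A_jg_jG=g_jG$. By Lemmas~\ref{two} and~\ref{Eis},
\[
0=\Omega\bigl(\chi\,\mathcal E_1(u),\,\mathcal E_j(u')\bigr)=\langle\alpha_1,\beta_1\rangle\,(u,S_{1j}u')+\langle\beta_j,\alpha_j\rangle\,(S_{j1}u,\chi_ju').
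\]
The last term vanishes, so $(u,S_{1j}u')=0$.

Put $w_\delta=\det(a_1,\delta a_j)^{-2}$ and $\nu_\delta=(u,\eps_1\delta u')=|A_1\cap\delta A_jh|$. These numbers do not depend on $k$, and the argument so far applies to every even $k\ge4$. Therefore
\[
\sideset{}{'}\sum_\delta\nu_\delta\,w_\delta^{\,l}=0\quad\text{for all }l\ge3,\qquad\text{and}\qquad\sideset{}{'}\sum_\delta\nu_\delta\,|w_\delta|^3<\infty.
\]
So the meromorphic function $\sum'_\delta\nu_\delta w_\delta^3/(1-w_\delta x)$ of $x\in\CC$ has zero Taylor series at the origin, and vanishes identically. The $\nu_\delta$ are non-negative, so its poles cannot cancel. Hence every $\nu_\delta$ in the sum is zero.

Now take $\delta\in\Delta$ with image $h^{-1}$. Then $1\in A_1\cap\delta A_jh$, so $\nu_\delta>0$. The double coset of $\delta$ must be the omitted one. But then $j=1$ and $h\in A_1\subseteq g_1G$, a contradiction.
\end{proof}

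\begin{proof}[Proof of Theorem~\ref{B}]
Let $M$ be cusped hyperbolic, and let $N$ be compact and orientable with $\widehat{\pi_1N}\cong\widehat{\pi_1M}$. By Proposition~\ref{WZ}(2), $N$ is cusped hyperbolic, so Convention~\ref{setup} applies.

Let $n$ be any common multiple of the constants given by Proposition~\ref{fill} for $\Gamma$ and $\Delta$. The groups $\Gamma/\ncl{P_1^n,\dots,P_s^n}$ and $\Delta/\ncl{Q_1^n,\dots,Q_s^n}$ are residually finite with completion $\Pi_n$. They therefore map isomorphically onto $G$ and $H$. By Theorem~\ref{equal}, $G=H$, and the image $g_i^{-1}A_ig_i$ of $P_i$ is conjugate in this group to the image $A_i$ of $Q_i$. Proposition~\ref{DG} gives $\Gamma\cong\Delta$. By Mostow--Prasad rigidity, $M$ and $N$ are homeomorphic.
\end{proof}

\end{document}
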